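\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\M{\mathcal{M}}
\newcommand\B{\mathcal{B}}
\newcommand\supp{\operatorname{supp}}
\newcommand\sgn{\operatorname{sgn}}
\def\MA/{Monge--Amp\`ere}

\title{Classical solutions of second order hyperbolic PDE:\\ uniqueness characterizes the \MA/ class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a smooth scalar second order hyperbolic PDE in $n\geq 3$ independent variables, we prove that $C^2$ solutions of the Cauchy problem with smooth data are locally unique if and only if the PDE is of \MA/ type. Every other such PDE has smooth Cauchy data with infinitely many solutions of class $C^{2,\alpha}$, for all $\alpha<4/45$, and for all $\alpha<1/6$ if $n\geq 6$. The two cases are separated by a quartic invariant of the hypersurfaces that the PDE defines in the Lagrangian Grassmannian. The extra solutions are built by convex integration, using many characteristic waves with random phases. If the quartic changes sign on the characteristic cone, a smooth solution can even be modified on a compact set. If it has no zero there, no small modification of this kind exists.
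\end{abstract}

\tableofcontents

\section{Introduction}

This article has two aims: (i) to decide for which second order hyperbolic PDE a classical solution is determined by smooth Cauchy data, and (ii) to express the answer through the geometry of hypersurfaces in the Lagrangian Grassmannian $LG(n,2n)$. We begin with the first.

Consider a smooth hyperbolic equation
\begin{equation}\label{PDE}
F(x,u,Du,D^2u)=0
\end{equation}
in $n$ independent variables. A classical solution is a $C^2$ function satisfying \eqref{PDE} at every point. Smooth Cauchy data on a spacelike hypersurface determine a smooth local solution. We ask: \emph{is it the only classical one?}

The theory of \eqref{PDE} at finite differentiability goes back, for $n=2$, to Lewy \cite{Lewy} and Hartman \& Wintner \cite{HW}. In any dimension the difference of two solutions satisfies a linear hyperbolic equation whose coefficients are as regular as $D^2u$. The energy method therefore gives uniqueness in the class $C^{2,1}$. The linear theory extends to log-Lipschitz coefficients \cite{CM}, but uniqueness can fail for H\"older coefficients \cite{CJS}. The latter examples do not decide our question. Their coefficients are chosen freely, whereas in \eqref{PDE} the function $F$ is smooth and any roughness must be produced by the solution itself.

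Convex integration has given non-uniqueness for continuous weak solutions of several hyperbolic \emph{systems}. For the compressible Euler equations \cite{GK,MQ2} the constructions adapt those for incompressible flow. For the nonlinear Lam\'e system, Mao \& Qu \cite{MQ1} exploit the presence of two wave speeds. The work closest to ours is that of Chen, Vasseur \& Yu \cite{CVY}, who construct continuous solutions of certain $2\times2$ systems in one space dimension. They assume that the characteristic fields are close to linearly degenerate, in order to control the second harmonic generated by each wave, and they obtain no H\"older exponent. See \cite{CFK} for uniqueness results in one dimension. For the scalar equation \eqref{PDE} no such assumption can be made. A wave produces a mean effect and a resonant second harmonic with one and the same coefficient. We know of no answer to our question in the literature.

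Our main result, Theorem \ref{thm:main}, is the following. \emph{For $n\geq3$, classical solutions of \eqref{PDE} with smooth Cauchy data are locally unique if and only if \eqref{PDE} is a \MA/ (MA) equation, i.e.\ a linear relation among the minors of $D^2u$. Otherwise uniqueness fails in $C^{2,\alpha}$ for every $\alpha<\alpha_n$, where}
\begin{equation}\label{alphan}
\alpha_3=\tfrac{4}{45},\qquad \alpha_4=\tfrac{2}{15},\qquad \alpha_5=\tfrac{12}{77},\qquad \alpha_n=\tfrac16\quad(n\geq6).
\end{equation}
We do not claim that these exponents are optimal.

We turn to the second aim. For fixed $(x,u,Du)$, equation \eqref{PDE} defines a hypersurface in the space of symmetric matrices, which is a chart of $LG(n,2n)$. Its tangent directions of rank one are the matrices $\xi\otimes\xi$ with $\xi$ characteristic. Its second fundamental form in these directions is a quartic $I(\xi)$. For $n=2$, the two values of $I$ are the \MA/ invariants in the form given by The \cite{The}. The quartic governs the Cauchy problem for three reasons.
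\begin{enumerate}
\item If $I$ vanishes, the PDE is MA \cite{Boillat,FKN}. It then has an energy identity that makes sense for $C^2$ functions.
\item If $I(\xi)\neq0$, an oscillation $a\cos\psi\;\xi\otimes\xi$ of the Hessian changes $F$ by about $\frac14a^2I(\xi)(1+\cos2\psi)$. The constant term can cancel an error in the equation.
\item If $n\geq3$, the oscillation can be shared among $N$ characteristic directions. The constant terms add up, while the second harmonics, given random phases, cancel up to a factor of about $N^{-1/2}$. The characteristic cone is curved, so different directions do not resonate and their interactions can be corrected.
\end{enumerate}
The third point is the new ingredient. The surrounding iteration is of the type introduced by Nash \cite{Nash} and developed in \cite{CDS,DS,Isett}. Correctors for non-resonant interactions are standard in weakly nonlinear geometric optics \cite{HMR} and also appear in \cite{CVY}. Uniform bounds for random trigonometric sums go back to Salem \& Zygmund \cite{SZ}.

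The paper is organized as follows. Section \ref{sec:geom} introduces the quartic and relates it to the MA class. Section \ref{sec:MA} proves uniqueness for MA equations. Section \ref{sec:osc} contains the construction: where $I$ takes a positive value, any small non-negative function can be added to the left side of \eqref{PDE} by a $C^1$-small change of $u$ (Theorem \ref{thm:flex}). Section \ref{sec:Cauchy} deduces the main theorem and explains the role of the sign of $I$. Table \ref{table:summary} previews the results.

\begin{table}[h]
\centering
\renewcommand\arraystretch{1.25}
\begin{tabular}{|c|c|c|}\hline
$I$ on the characteristic cone & Example & Consequence\\ \hline\hline
zero at all points of the PDE & $u_{tt}=u_{xx}+u_{yy}+\det D^2u$ & uniqueness in $C^2$\\ \hline
not identically zero & $u_{xt}=\frac12u_{xx}^2+u_{yy}$ & non-uniqueness in $C^{2,\alpha}$\\ \hline
takes both signs & $u_{tt}=u_{xx}+u_{yy}+u_{xx}^2-u_{yy}^2$ & compact modifications exist\\ \hline
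has no zero & $u_{xx}+u_{yy}=\exp(u_{tt})-1$ & no small compact modifications\\ \hline
\end{tabular}
\caption{Hyperbolic PDE for $n\geq3$. The examples are taken near $D^2u=0$. The last two rows are special cases of the second.}
\label{table:summary}
\end{table}

\section{The geometry of second order PDE in $n$ variables}
\label{sec:geom}

\subsection{Symbols and the Cauchy problem}

Let $J^2=J^2(\R^n,\R)$ have coordinates $z=(x,u,p,X)$, where $x=(x^0,\dots,x^{n-1})$ and $X$ is a symmetric matrix. Let $F$ be a smooth function on an open subset of $J^2$, and write $F[u]=F\circ j^2u$. We denote the first two derivatives of $F$ in $X$ by
\[
g_z\cdot Y=g_z^{ij}Y_{ij}=D_XF(z)Y,\qquad H_z(Y,Y')=D_X^2F(z)(Y,Y').
\]
The symmetric form $g_z(\xi,\eta)=g_z^{ij}\xi_i\eta_j$ is the \emph{symbol}. A nonzero covector $\xi$ is \emph{null}, or characteristic, if $g_z(\xi,\xi)=0$. The PDE $\Sigma=\{F=0\}$ is \emph{hyperbolic} if $g_z$ has signature $(1,n-1)$, up to sign, for all $z\in\Sigma$. With the sign so chosen, a hypersurface with conormal $\xi$ is \emph{spacelike} if $g_z(\xi,\xi)>0$.

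By local existence for strictly hyperbolic equations \cite[Chapter 16]{Taylor}, every point of a hyperbolic $\Sigma$ is the 2-jet of a smooth solution. Any smooth spacelike Cauchy data compatible with that 2-jet are attained by such a solution.

\begin{defn}\label{defn:unique}
A hyperbolic PDE $\Sigma$ has \emph{uniqueness in a class $\mathcal C$} if the following holds. Let $\bar u$ be a smooth solution near $x_0$, and let $S\ni x_0$ be a smooth hypersurface that is spacelike at $j^2\bar u(x_0)$. Then every solution $u\in\mathcal C$ with
\[
j^1u=j^1\bar u\ \text{ on }S,\qquad j^2u(x_0)=j^2\bar u(x_0)
\]
agrees with $\bar u$ near $x_0$.
\end{defn}

The condition at $x_0$ only selects a root of $F=0$ for the second normal derivative.

\subsection{The \MA/ quartic}

\begin{defn}
The \emph{\MA/ quartic} of $F$ at $z$ is $I_z(\xi)=H_z(\xi\otimes\xi,\xi\otimes\xi)$.
\end{defn}

For $n=2$ and null $\xi$, this is the Hessian formula of \cite[Section 4.3]{The}. Suppose that $z\in\Sigma$ and $\xi$ is null. Then the line $X+s\,\xi\otimes\xi$ is tangent to the fibre of $\Sigma\to J^1$, and $I_z(\xi)$ measures its second order deviation from that fibre. Multiplying $F$ by a nonvanishing function $f$ multiplies $I_z(\xi)$ by $f(z)$. Hence the cases in Table \ref{table:summary} depend only on $\Sigma$.

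Let $\M$ be the span of the minors of $X$ of all sizes $0,\dots,n$. These are the Pl\"ucker coordinates on $LG(n,2n)$. The space $\M$ is graded, and is invariant under translations, congruences and differentiation. Its elements are affine along every line with direction $\xi\otimes\xi$.

\begin{defn}
$\Sigma$ is a \emph{\MA/ equation} if near each of its points it is the zero set of a smooth function $P$ with $P(x,u,p,\cdot)\in\M$ and $D_XP\neq0$.
\end{defn}

The vanishing of $I$ on null covectors is the complete exceptionality condition of Boillat \cite{Boillat}. We use his characterization in the following form, due to Ferapontov, Kruglikov \& Novikov.

\begin{thm}[{\cite[Theorem 2]{FKN}}]\label{thm:FKN}
Let $X_{00}=f$ be a hypersurface in the space of symmetric matrices, with nondegenerate symbol, where $f$ is a function of the other entries. It is locally given by a nontrivial linear relation among the minors of $X$ if and only if, at each point, $d^2f$ is a linear combination of the $2\times2$ minors of $dX$, restricted to the hypersurface.
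\end{thm}

\begin{prop}\label{prop:MA}
Let $\Sigma$ be hyperbolic and $n\geq3$. Then $\Sigma$ is MA if and only if $I_z(\xi)=0$ for all $z\in\Sigma$ and all null $\xi$.
\end{prop}

\begin{proof}
Necessity holds because elements of $\M$ are affine along rank one lines. For the converse, note that the real null cone is Zariski dense in an irreducible quadric. So $I_z(\xi)=g_z(\xi,\xi)\beta(\xi,\xi)$ for some symmetric form $\beta$. The quadratic form $H_z(Y,Y)-(g_z\cdot Y)(\beta\cdot Y)$ vanishes on all $\xi\otimes\xi$, so it is a combination of $2\times2$ minors. Choose linear coordinates with $g_z^{00}\neq0$. Then $d^2f$ is a multiple of the restriction of $H_z$ to $\{g_z\cdot Y=0\}$. By Theorem \ref{thm:FKN}, each germ of a fibre of $\Sigma$ is annihilated by a nonzero element of $\M$.

It remains to choose this element smoothly. For $z\in\Sigma$, let $\ell_z\subset\M$ consist of those $P$ whose restriction to the fibre has zero $n$-jet at $z$. We claim that a nonzero $P\in\ell_z$ has nonzero differential at $z$. Otherwise, translate so that $X=0$. The lowest homogeneous part $P_d\in\M$ of $P$ has degree $2\leq d\leq n$ and vanishes on the tangent hyperplane. Thus $P_d(Y)=(g_z\cdot Y)Q(Y)$. Since $P_d$ is affine along $\xi\otimes\xi$, the polynomial $Q$ is constant along $\xi\otimes\xi$ whenever $g_z(\xi,\xi)\ne0$. These directions span, so $Q$ is constant, which contradicts $d\geq2$.

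The differential of any $P\in\ell_z$ is a multiple of $g_z$, so $\dim\ell_z=1$. As the kernel of a smooth family of linear maps of constant rank, $\ell_z$ depends smoothly on $z$. It is spanned by a polynomial vanishing on the germ of the fibre, so it is locally constant along fibres. A smooth local generator $P(x,u,p,\cdot)$ is the required function.
\end{proof}

\section{\MA/ equations}
\label{sec:MA}

In this section subscripts on $w$ denote partial derivatives, and repeated indices are summed.

\subsection{An energy current}

Let $M\in\M$ be homogeneous of degree $d\geq1$. Write $DM(X)Y=M^{ij}Y_{ij}$ and $D^2M(X)(Y,Y')=M^{ij,kl}Y_{ij}Y'_{kl}$, with coefficients symmetric in each pair of indices. Evaluating these at $X=D^2w$, define
\begin{equation}\label{current}
T^k_M=\frac1d\,w_0M^{kj}w_j-\frac{1}{d(d+1)}\left(\delta^k_0M^{ij}-M^{ij,kl}w_{0l}\right)w_iw_j.
\end{equation}
This current involves no third derivatives, and $|T_M|\leq C|Dw|^2|D^2w|^{d-1}$.

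\begin{lem}\label{lem:current}
For every $w\in C^2$ we have $\partial_kT^k_M=w_0\,M(D^2w)$ in the sense of distributions.
\end{lem}

\begin{proof}
By approximation we may take $w$ smooth. Since $M$ is affine along rank one lines,
\begin{equation}\label{cyclic}
M^{ij,kl}+M^{ik,jl}+M^{il,jk}=0.
\end{equation}
Hence $\partial_iM^{ij}=M^{ij,kl}w_{ikl}=0$. Applying this to $M^{ij}\in\M$ gives $\partial_kM^{ij,kl}=0$. Contracting \eqref{cyclic} with $w_{ik}$ and using Euler's identity gives $2M^{ij,kl}w_{ik}=-(d-1)M^{jl}$. Put $U=M^{ij}w_{0i}w_j$ and $V=M^{ij,kl}w_{0kl}w_iw_j$. Then
\begin{align*}
\partial_k(w_0M^{kj}w_j)&=U+d\,w_0M,\\
\partial_0(M^{ij}w_iw_j)&=2U+V,\\
\partial_k(M^{ij,kl}w_{0l}w_iw_j)&=V-(d-1)U.
\end{align*}
Substitution in \eqref{current} proves the lemma.
\end{proof}

\subsection{Uniqueness of classical solutions}

\begin{thm}\label{thm:unique}
Every hyperbolic MA equation has uniqueness in $C^2$.
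\end{thm}

\begin{proof}
Let $u,\bar u,S,x_0$ be as in Definition \ref{defn:unique}, and put $w=u-\bar u$. The MA class is preserved by changes of the independent variables and by subtraction of a smooth function from $u$. We may therefore assume that $x_0=0$, $S=\{x^0=0\}$ and $P[w]=0$. Here $P(x,u,p,\cdot)\in\M$, $P(x,0,0,0)=0$, and the symbol at the origin is $\operatorname{diag}(1,-1,\dots,-1)$. Note that $D^2w(0)=0$.

Let $M_d(x,\cdot)$ be the part of degree $d$ of $P(x,0,0,\cdot)$. Since $D^2w$ is locally bounded,
\[
\sum_{d=1}^nM_d(x,D^2w)=O(|w|+|Dw|).
\]
Put $e=w^2+|Dw|^2$ and $T^k=\frac12\delta_0^kw^2+\sum_dT^k_{M_d(x,\cdot)}$. Expand each $M_d(x,\cdot)$ in a fixed basis and apply Lemma \ref{lem:current}. Derivatives of the coefficients contribute $O(|Dw|^2)$. So $T$ is continuous and $|\partial_kT^k|\leq Ce$.

Write $x=(x^0,x')$ and $T=(T^0,T')$. The terms with $d\geq2$ are $o(1)\,e$ as $x\to0$, and the term with $d=1$ is the usual energy current. Hence $T^0\geq e/4$ and $|T'|\leq e$ near the origin. For small $\varepsilon>0$, consider the lens on which $x^0>0$ and $\zeta:=\varepsilon-x^0-|x'|^2>0$. There $T^k\partial_k\zeta\leq0$. The field $\zeta\exp(-sx^0)T$ vanishes on the boundary of the lens, because $T=0$ on $S$. Integrating its divergence gives
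\[
0\leq\int\left(C-\frac s4\right)e\,\zeta\exp(-sx^0)\,dx.
\]
Taking $s>4C$ shows that $w=0$ on the lens. The same argument applies for $x^0<0$.
\end{proof}

\section{Equations of non-\MA/ type}
\label{sec:osc}

The construction works for any indefinite signature, and the base point need not lie on $\Sigma$. We write $r_+=\max(r,0)$.

\begin{thm}\label{thm:flex}
Let $n\geq3$, and let $F$ be smooth near $z_0\in J^2$. Suppose that $g_{z_0}$ is nondegenerate of signature $(n_+,n_-)$, and that $I_{z_0}(\xi_*)>0$ for some null $\xi_*$. Let
\[
m=\min\{\max(n_+,n_-)-1,\,4\},\qquad 0<\alpha<\frac{4m}{(m+4)(m+8)}.
\]
There is a neighbourhood $\mathcal U$ of $z_0$, and for each $\varepsilon>0$ there is $\delta_0>0$, with the following property. Let $v$ be smooth on an open set $\Omega$ with $j^2v(\Omega)\subset\mathcal U$, let $r\in C_c^\infty(\Omega)$ satisfy $r\leq\delta_0$, and let $\eta>0$. Then there is $w\in C_c^{2,\alpha}(\Omega)$ such that
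\[
F[v+w]=F[v]+r_+,\qquad |D^2w|\leq\varepsilon,\qquad |w|+|Dw|\leq\eta\,r_+^2,
\]
and $D^2w=0$ wherever $r\leq0$.
\end{thm}

In the hyperbolic case $m=\min(n-2,4)$, and the bound on $\alpha$ is \eqref{alphan}. The proof occupies this section.

\subsection{A family of null covectors}
\label{sec:null}

Put $g_0=g_{z_0}$, and choose a null $\xi_{**}$ with $g_0(\xi_*,\xi_{**})=1$. The orthogonal complement of $\xi_*$ and $\xi_{**}$ has signature $(n_+-1,n_--1)$. It therefore contains an $m$-dimensional definite subspace, which we identify with $\R^m$ so that $|\omega|^2=|g_0(\omega,\omega)|$. For a symmetric form $g$ near $g_0$ and $\omega\in\R^m$, set
\[
\xi(g,\omega)=(g_0^{-1}g)^{-1/2}\left(\xi_*+\omega-\tfrac12g_0(\omega,\omega)\,\xi_{**}\right).
\]
The first factor is an isometry from $g_0$ to $g$. Hence $\xi(g,\omega)$ is null for $g$, and
\begin{equation}\label{curved}
|g(\Delta,\Delta)|=|\omega-\omega'|^2,\qquad\text{where }\Delta=\xi(g,\omega)-\xi(g,\omega').
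\end{equation}

Let $\B_k\subset J^2$ be the closed ball of radius $k\rho$ about $z_0$. Fix $\rho>0$ and a ball $O\subset\R^m$ about $0$, so small that the following hold for all $z\in\B_3$ and $\omega\in O$:
\begin{itemize}
\item Lemma \ref{lem:eikonal} of the Appendix applies to the pair $(g_z,\xi(g_z,\omega))$;
\item $I_z(\xi)\geq c_0$ whenever $|\xi-\xi(g_z,\omega)|\leq c_0$, where $c_0>0$ is a constant.
\end{itemize}
We take $\mathcal U$ to be the interior of $\B_1$.

\subsection{Admissible functions}

Fix $0<\sigma\leq1/100$, to be chosen in terms of $\alpha$, and put
\[
\gamma=1+\frac m8\in\left[\frac98,\frac32\right],\qquad K=\lceil2/\sigma\rceil.
\]
Let $\Omega,v,r$ be as in Theorem \ref{thm:flex}, and extend $r$ by zero. Put $G=\{r>0\}$ and
\[
R[u]=F[v]+r-F[u].
\]
Our goal is to make $R[u]$ vanish on $G$.

\begin{defn}
Let $0<\delta<1$. A function $u\in C^\infty(\Omega)$ is \emph{$(\delta,\lambda)$-admissible} if:
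\begin{enumerate}
\item[(A1)] $\lambda\delta^2\geq1+\sup|Dr|$, and $|D^K(F[v]+r)|\leq\lambda^K$ on $G$;
\item[(A2)] $\supp(u-v)\subset\{r>\delta\}$, and $\delta\leq R[u]\leq5\delta$ on $\{r\geq\delta\}$;
\item[(A3)] $|D^l(j^2u)|\leq\delta^{1/4}\lambda^l$ on $G$ for $1\leq l\leq K$.
\end{enumerate}
\end{defn}

By (A2), $R[u]=r$ on $\{r\leq\delta\}$. In particular $0<R[u]\leq5\delta$ on $G$.

\begin{prop}\label{prop:stage}
There is $\delta_*>0$, depending only on $F$, $\sigma$ and the data of Section \ref{sec:null}, with the following property. Let $\delta\leq\delta_*$, and let $u$ be $(\delta,\lambda)$-admissible with $j^2u(G)\subset\B_2$. Put
\[
\delta'=\delta^{\gamma-4\sigma},\qquad\Lambda=\lambda\,\delta^{1/2-\gamma-\sigma}.
\]
Then there is $w\in C_c^\infty(\{r>\delta'\})$ such that $u+w$ is $(\delta',\Lambda)$-admissible and
\begin{equation}\label{w-est}
|D^lw|\leq\delta^{1/2-2\sigma}\Lambda^{l-2}\qquad(0\leq l\leq K+2).
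\end{equation}
\end{prop}

We prove this in Sections \ref{sec:amp}--\ref{sec:pert}. Constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $F$, $\sigma$, the data of Section \ref{sec:null}, and the order of the derivative being estimated. They are independent of $\Omega,v,r,u,\delta,\lambda$. We decrease $\delta_*$ finitely many times without comment. We use the parameters
\[
\mu=\lambda\delta^{-\sigma},\qquad\theta=\delta^{1/4},\qquad\tau=\delta^{1/4+\sigma}.
\]
Note that $\mu\geq1$, $\mu/\Lambda=\delta^{\gamma-1/2}$ and $\delta^2\ll\delta'\ll\delta$.

\subsection{Smoothing and the amplitude}
\label{sec:amp}

Let $G'=\{r>\delta'/2\}$. By (A1), $r$ varies by $O(\delta^2)$ over distances $O(1/\mu)$. So the $O(1/\mu)$-neighbourhood of $G'$, in which we work, lies in $G$.

Fix a smooth kernel supported in the unit ball, with integral $1$ and vanishing moments of orders $1,\dots,K-1$. A tilde denotes convolution with this kernel at scale $1/\mu$. Write $Z=j^2u$ and $R=R[u]$. By (A1), (A3) and the chain rule, $|D^KZ|+|D^KR|\lesssim\lambda^K$ on $G$. Since $(\lambda/\mu)^K\leq\delta^2$ and $|DZ|\leq\tau\mu$, we get
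\begin{equation}\label{smooth}
|Z-\tilde Z|+|R-\tilde R|\lesssim\delta^2,\qquad|D^l\tilde Z|\lesssim\tau\mu^l,\qquad|D^l\tilde R|\lesssim\delta\mu^l\qquad(l\geq1).
\end{equation}
From now on $g=g_{\tilde Z(x)}$ and $H=H_{\tilde Z(x)}$. Their derivatives of order $l\geq1$ are $O(\tau\mu^l)$.

Fix a smooth function $\mathcal A$ on $\R$ which vanishes for $s\leq7/2$, equals $\sqrt{s-3}$ for $s\geq4$, and lies between $0$ and $\sqrt{s-3}$ in between. Define
\[
A=\sqrt{\delta'}\,\mathcal A(\tilde R/\delta')\quad\text{on }G',\qquad A=0\quad\text{elsewhere}.
\]
At points of $G'$ with $r\leq2\delta'$ we have $R=r$, so $\tilde R<3\delta'$. Thus $A$ is smooth and supported in $\{r\geq2\delta'\}$. By construction,
\begin{equation}\label{A-prop}
3\delta'\leq\tilde R-A^2\leq4\delta'\ \text{ on }\supp A,\qquad\tilde R\leq4\delta'\ \text{ on }G'\setminus\supp A.
\end{equation}

\begin{lem}\label{lem:A}
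$|D^lA|\lesssim\delta^{1/2}\mu^l$ for all $l\geq0$.
\end{lem}

\begin{proof}
We have $|\mathcal A^{(l)}(s)|\lesssim s^{1/2-l}$ for $s\geq3$. By the chain rule it suffices to show that $|D^l\tilde R|\lesssim\tilde R\mu^l$ at each $x\in\supp A$, for $l\geq1$. If $r(x)\geq\delta/2$, then $\tilde R(x)\geq\delta/3$ and \eqref{smooth} applies. Otherwise $R=r$ on the ball of radius $2/\mu$ about $x$. Then (A1) gives $|D^l\tilde R(x)|\lesssim\mu^{l-1}\sup|Dr|\leq\delta^2\mu^l\leq\tilde R(x)\mu^l$.
\end{proof}

\subsection{Characteristic phases}

Fix $\chi\in C_c^\infty((-1,1)^n)$ with $\sum_{\nu\in\Z^n}\chi(y-\nu)^2=1$. Let $Q_\nu=\{x:|\mu x-\nu|_\infty\leq1\}$. We keep only the finitely many cubes $Q_\nu$ that meet $\supp A$. Choose $2^n$ disjoint subsets of $O\cap\theta\Z^m$, labelled by $\Z^n/2\Z^n$ and each of cardinality
\begin{equation}\label{N}
N\asymp\theta^{-m}=\delta^{2-2\gamma}.
\end{equation}
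An \emph{index} is a pair $j=(\nu_j,\omega_j)$, where $Q_{\nu_j}$ is one of our cubes and $\omega_j$ lies in the subset labelled by the class of $\nu_j$. Order the indices arbitrarily, and put $\chi_j(x)=\chi(\mu x-\nu_j)$. Then $\sum_j\chi_j^2=N$ on $\supp A$.

Distinct cubes in the same class have cutoffs with disjoint supports. So at any point $x$, at most $2^nN$ indices have $x\in\supp\chi_j$, and their $\omega_j$ are distinct.

Apply Lemma \ref{lem:eikonal} in the variable $y=\mu x-\nu_j$, and divide the resulting function by $\mu$. This gives a smooth $\varphi_j$ on $Q_{\nu_j}$ with
\begin{equation}\label{phase}
g(d\varphi_j,d\varphi_j)=0,\qquad\left|D^l\big(d\varphi_j-\xi(g(\nu_j/\mu),\omega_j)\big)\right|\lesssim\tau\mu^l\quad(l\geq0).
\end{equation}
Define
\[
h_{jk}=g(d\varphi_j,d\varphi_k),\qquad H_{jk}=H(d\varphi_j\otimes d\varphi_j,\,d\varphi_k\otimes d\varphi_k).
\]
Then $H_{jj}\geq c_0$ and $|D^lH_{jk}|\lesssim\mu^l$. The next lemma says that distinct waves do not resonate.

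\begin{lem}\label{lem:nonres}
If $j\neq k$, then on $\supp\chi_j\cap\supp\chi_k$ we have $h_{jk}\neq0$ and
\[
|D^l(1/h_{jk})|\lesssim|\omega_j-\omega_k|^{-2}\mu^l\qquad(l\geq0).
\]
\end{lem}

\begin{proof}
Put $d=|\omega_j-\omega_k|\geq\theta$, so that $\tau\leq\delta^\sigma d$. Let $\zeta=d\varphi_j-d\varphi_k$. Both phases are null, so $h_{jk}=-\frac12g(\zeta,\zeta)$. By \eqref{phase},
\[
\zeta(x)=\xi(g(x),\omega_j)-\xi(g(x),\omega_k)+O(\tau),\qquad|D^l\zeta|\lesssim d\mu^l\quad(l\geq0).
\]
Now \eqref{curved} gives $|h_{jk}|=\frac12d^2+O(\tau d)\geq\frac14d^2$. The product rule gives $|D^lh_{jk}|\lesssim d^2\mu^l$, and the lemma follows.
\end{proof}

\subsection{Wave sums}

Let $\psi_j=\Lambda\varphi_j+\vartheta_j$, where the constants $\vartheta_j$ are still to be chosen.

\begin{defn}
A \emph{wave sum of size $M$} is an expression $S=\operatorname{Re}\sum_\Psi f_\Psi e^{i\Psi}$, where $\Psi$ runs over $\psi_j$, $2\psi_j$ and $\psi_j\pm\psi_k$ $(j<k)$, subject to the following conditions.
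\begin{itemize}
\item Each $f_\Psi$ is smooth, possibly tensor-valued, and independent of the $\vartheta_j$.
\item Each $f_\Psi$ is supported in $\supp\chi_j$ for every index $j$ occurring in $\Psi$.
\item For all $x$ and all $l\geq0$, we have $\left(\sum_\Psi|D^lf_\Psi(x)|^2\right)^{1/2}\lesssim M\mu^l$.
\end{itemize}
\end{defn}

By \eqref{phase}, the derivative of a wave sum of size $M$ is a wave sum of size $M\Lambda$.

We need two standard facts. Bonami's inequality \cite{Bonami} states that a real polynomial $P$ of degree at most $2$ in independent uniform signs satisfies $\|P\|_{L^p}\leq(p-1)\|P\|_{L^2}$ for $p\geq2$. The local lemma \cite{EL} concerns finitely many events, each independent of the family of all but at most $d\geq1$ of the others. It states that if each has probability at most $1/(4d)$, then with positive probability none occurs.

\begin{lem}\label{lem:random}
Given $O(1)$ wave sums, the $\vartheta_j$ can be chosen so that each of these sums $S$ satisfies $\sup|S|\leq\delta^{-\sigma/2}M$, where $M$ is its size.
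\end{lem}

\begin{proof}
Take $e^{i\vartheta_j}=(\epsilon_j+i\epsilon_j')/\sqrt2$, with independent uniform signs $\epsilon_j,\epsilon_j'$. Up to unimodular constants, the variables $e^{i\vartheta_j}$, $e^{2i\vartheta_j}$ and $e^{i(\vartheta_j\pm\vartheta_k)}$ are distinct characters of a power of $\Z/4\Z$. They are therefore orthonormal. They are also polynomials of degree at most $2$ in the signs.

Fix $p=2(n+1)/\sigma$. Bonami's inequality gives, at every $x$,
\[
\mathbb E\left(|S(x)|^p+\Lambda^{-p}|DS(x)|^p\right)\lesssim M^p.
\]
Since $p>n$, the Sobolev inequality on subcubes of side $1/\Lambda$ gives
\[
\sup_{Q_\nu}|S|^p\lesssim\Lambda^n\int_{Q_\nu}\left(|S|^p+\Lambda^{-p}|DS|^p\right)dx.
\]
Hence $\mathbb E\sup_{Q_\nu}|S|^p\lesssim(\Lambda/\mu)^nM^p\leq\delta^{-n}M^p$.

Let $\mathcal E_\nu$ be the event that one of the required bounds fails on $Q_\nu$. By Markov's inequality its probability is $O(\delta^{p\sigma/2-n})=O(\delta)$. It depends only on the $\vartheta_j$ with $|\nu_j-\nu|_\infty\leq1$. So it is independent of the family of all $\mathcal E_{\nu'}$ with $|\nu'-\nu|_\infty\geq3$, and the local lemma applies with $d=5^n$. Outside the cubes all wave sums vanish.
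\end{proof}

The use of the local lemma makes this bound independent of the number of cubes, and hence of $\lambda$.

\subsection{The perturbation}
\label{sec:pert}

Define
\[
a_j=\frac{2A\chi_j}{\sqrt{NH_{jj}}},\qquad b_{jk}=\frac{a_ja_kH_{jk}}{4h_{jk}}\quad(j<k),
\]
both extended by zero. Set $w=w_1+w_2$, where
\[
w_1=\Lambda^{-2}\sum_ja_j\cos\psi_j,\qquad
w_2=\Lambda^{-2}\sum_{j<k}b_{jk}\big(\cos(\psi_j+\psi_k)-\cos(\psi_j-\psi_k)\big).
\]
Then $w$ is smooth and supported in $\supp A\subset\{r>\delta'\}$.

By Lemma \ref{lem:A}, $|D^la_j|\lesssim(\delta/N)^{1/2}\mu^l$. Thus $w_1$ is a wave sum of size $\delta^{1/2}\Lambda^{-2}$. Lemma \ref{lem:nonres}, \eqref{N} and the condition $m\leq4$ give, at every point,
\[
\sum_{j<k}|D^lb_{jk}|^2\lesssim\mu^{2l}\,\frac{\delta^2}{N^2}\cdot N\,\theta^{-4}\sum_{\substack{\iota\in\Z^m\\0<|\iota|\lesssim1/\theta}}|\iota|^{-4}
\lesssim\mu^{2l}\,\delta^{2\gamma-1}|\log\delta|.
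\]
Thus $w_2$ is a wave sum of size $\delta^{\gamma-1/2}|\log\delta|\,\Lambda^{-2}$.

We now compute the leading terms. In the Hessian of either sum, each term carrying fewer than two factors of $\Lambda$ from differentiation gains a factor $\mu/\Lambda=\delta^{\gamma-1/2}$. For $w_1$ this gives
\begin{equation}\label{id1}
D^2w_1=W+E_0,\qquad W=-\sum_ja_j\cos\psi_j\;d\varphi_j\otimes d\varphi_j,\qquad g\cdot W=0,
\end{equation}
where $E_0$ is a wave sum of size $\delta^\gamma$. For $w_2$ we use $g(d\varphi_j\pm d\varphi_k,d\varphi_j\pm d\varphi_k)=\pm2h_{jk}$ to get
\begin{equation}\label{id2}
g\cdot D^2w_2=-\sum_{j<k}a_ja_kH_{jk}\cos\psi_j\cos\psi_k+E_1,
\end{equation}
where $E_1$ is a wave sum of size $\delta^{2\gamma-1}|\log\delta|\leq\delta^\gamma$. Finally, the definition of $a_j$ gives
\begin{equation}\label{id3}
\tfrac12H(W,W)=A^2+\sum_{j<k}a_ja_kH_{jk}\cos\psi_j\cos\psi_k+E_2,\qquad E_2=\frac{A^2}{N}\sum_j\chi_j^2\cos2\psi_j.
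\end{equation}
The term $E_2$ collects the resonant second harmonics. It is a wave sum of size $\delta N^{-1/2}\asymp\delta^\gamma$.

\begin{proof}[Proof of Proposition \ref{prop:stage}]
Apply Lemma \ref{lem:random} to $E_0,E_1,E_2$ and to $D^lw_1,D^lw_2$ for $0\leq l\leq K+2$. We obtain
\begin{equation}\label{sup}
|D^lw_1|\leq\delta^{1/2-\sigma}\Lambda^{l-2},\qquad|D^lw_2|\leq\delta^{\gamma-1/2-\sigma}\Lambda^{l-2},\qquad|E_0|+|E_1|+|E_2|\leq\delta^{\gamma-\sigma}.
\end{equation}
This proves \eqref{w-est}, and shows that $j^2(u+w)(G)\subset\B_3$.

On $\supp A$, Taylor's formula and \eqref{smooth} give
\[
F[u+w]-F[u]=g\cdot D^2w+\tfrac12H(D^2w,D^2w)+O\big(\delta^2+|w|+|Dw|+|D^2w|^3\big).
\]
By \eqref{sup} we have
\[
|w|+|Dw|\lesssim\delta^{\gamma-\sigma},\qquad|D^2w|^3\lesssim\delta^{3/2-3\sigma},\qquad|D^2w-W|\lesssim\delta^{\gamma-1/2-\sigma}.
\]
In particular $H(D^2w,D^2w)=H(W,W)+O(\delta^{\gamma-2\sigma})$. Now combine \eqref{id1}--\eqref{id3}. The sums over $j<k$ cancel, and since $\gamma\leq3/2$ we are left with
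\[
F[u+w]-F[u]=A^2+O(\delta^{\gamma-3\sigma})=A^2+O(\delta^\sigma\delta').
\]
By \eqref{smooth} and \eqref{A-prop}, it follows that $\delta'\leq R[u+w]\leq5\delta'$ on $\supp A$. At a point of $\{r\geq\delta'\}$ outside $\supp A$ we have $R[u+w]=R\geq\min(r,\delta)\geq\delta'$, and $R\leq5\delta'$ by \eqref{smooth} and \eqref{A-prop}. This proves (A2) for $u+w$.

Condition (A1) persists because $\Lambda\geq\lambda$ and $\Lambda\delta'^2=\lambda\delta^2\cdot\delta^{\gamma-3/2-9\sigma}\geq\lambda\delta^2$. For (A3), use $\lambda/\Lambda\leq\delta^{1/2}$ and \eqref{w-est}. For $1\leq l\leq K$,
\[
|D^l(j^2(u+w))|\leq\delta^{1/4}\lambda^l+O(\delta^{1/2-2\sigma}\Lambda^l)\leq\delta^{3/8}\Lambda^l\leq\delta'^{1/4}\Lambda^l.\qedhere
\]
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{thm:flex}]
Put
\[
\beta=\gamma-4\sigma>1,\qquad s=\frac{\gamma-1/2+\sigma}{\beta-1}\geq2.
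\]
As $\sigma\to0$,
\[
\frac{1/2-2\sigma}{\beta s}\longrightarrow\frac{\gamma-1}{\gamma(2\gamma-1)}=\frac{4m}{(m+4)(m+8)}.
\]
So we can fix $\sigma$ with $\alpha\beta s<1/2-2\sigma$. Define $\delta_{q+1}=\delta_q^\beta$ and $\lambda_q=\lambda_0(\delta_0/\delta_q)^s$. Then $\lambda_{q+1}=\lambda_q\delta_q^{1/2-\gamma-\sigma}$, as in Proposition \ref{prop:stage}. Choose $\delta_0\leq\delta_*$ so that
\begin{equation}\label{sum}
3\sum_{q\geq0}\delta_q^{1/2-2\sigma}\leq\min(\varepsilon,\rho,1).
\end{equation}

The set $G$ is relatively compact in $\Omega$, and $R[v]=r\leq\delta_0$. Hence $u_0=v$ is $(\delta_0,\lambda_0)$-admissible for all large $\lambda_0$. Proposition \ref{prop:stage} now gives $(\delta_q,\lambda_q)$-admissible functions $u_q$ for all $q$. At each step, \eqref{w-est} and \eqref{sum} keep $j^2u_q(G)$ in $\B_2$. Interpolating \eqref{w-est} between $l=2$ and $l=3$, we find
\[
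\|u_{q+1}-u_q\|_{C^{2,\alpha}}\lesssim\delta_q^{1/2-2\sigma}\lambda_{q+1}^\alpha\leq\lambda_0^\alpha\,\delta_q^{1/2-2\sigma-\alpha\beta s}.
\]
This is summable, so $u_q-v$ converges in $C^{2,\alpha}$ to a function $w$ with $|D^2w|\leq\varepsilon$.

Where $r\leq0$, the function $w$ vanishes together with its first two derivatives, because each $u_q-v$ does. Where $r>0$, (A2) gives $R[v+w]=0$. Thus $F[v+w]=F[v]+r_+$. Finally, $u_{q+1}-u_q$ is supported in $\{r>\delta_{q+1}\}$, and there $\lambda_{q+1}^{-1}\leq r^2/(\lambda_0\delta_0^2)$. So \eqref{w-est} and \eqref{sum} give $|w|+|Dw|\leq r_+^2/(\lambda_0\delta_0^2)$. It remains to take $\lambda_0\geq1/(\eta\delta_0^2)$.
\end{proof}

\section{The Cauchy problem}
\label{sec:Cauchy}

In Theorems \ref{thm:nonunique}, \ref{thm:main} and \ref{thm:sign}, $\Sigma=\{F=0\}$ is a smooth hyperbolic PDE in $n\geq3$ variables, and $0<\alpha<\alpha_n$.

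\subsection{Non-uniqueness and the characterization of the MA class}

\begin{thm}\label{thm:nonunique}
Let $\bar u$ be a smooth solution near $x_0$, and let $z=j^2\bar u(x_0)$. Suppose that $I_z(\xi)\neq0$ for some null $\xi$. Let $t$ be a smooth function with $t(x_0)=0$ and $g_z(dt,dt)\neq0$. Then there are uncountably many germs at $x_0$ of $C^{2,\alpha}$ solutions that agree with $\bar u$ on $\{t\leq0\}$.
\end{thm}

\begin{proof}
Replacing $F$ by $-F$ if necessary, assume that $I_z(\xi)>0$. Put $\kappa=g_z(dt,dt)$. Let $f(t)=\exp(-1/t)$ for $t>0$, and $f(t)=0$ otherwise. For $c>0$ define
\[
v=\bar u-c\,\sgn(\kappa)\,f(t).
\]
Both $f$ and $f'$ are $o(f'')$ as $t\downarrow0$. Since $F[\bar u]=0$, Taylor's formula gives
\[
F[v]=-c\,|\kappa|\,f''(t)\,(1+o(1))\qquad(x\to x_0).
\]
Take $\mathcal U$ and $\delta_0$ from Theorem \ref{thm:flex}, with $\varepsilon=1$. On a small ball $\Omega$ about $x_0$ we have $j^2v\in\mathcal U$ and $-\delta_0\leq F[v]\leq0$. Let $r$ be the product of $-F[v]$ with a cutoff in $C_c^\infty(\Omega;[0,1])$ that equals $1$ near $x_0$.

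Theorem \ref{thm:flex}, with $\eta=1$, gives $u=v+w\in C^{2,\alpha}$ with $F[u]=0$ near $x_0$ and $u=\bar u$ for $t\leq0$. Moreover $|w|\leq r^2=o(f(t))$. Hence $(u-\bar u)/f(t)\to-c\,\sgn(\kappa)$ as $x\to x_0$ in $\{t>0\}$. Different values of $c$ therefore give different germs.
\end{proof}

\begin{thm}[Uniqueness characterizes the \MA/ class]\label{thm:main}
The following are equivalent:
\begin{enumerate}
\item $\Sigma$ is a \MA/ equation;
\item $\Sigma$ has uniqueness in $C^2$;
\item $\Sigma$ has uniqueness in $C^{2,\alpha}$.
\end{enumerate}
\end{thm}

\begin{proof}
Theorem \ref{thm:unique} gives $(1)\Rightarrow(2)$, and $(2)\Rightarrow(3)$ is trivial. Suppose that $\Sigma$ is not MA. By Proposition \ref{prop:MA}, $I_z(\xi)\neq0$ for some $z\in\Sigma$ and some null $\xi$. Take a smooth solution with 2-jet $z$, and a spacelike hyperplane $\{t=0\}$ through the base point. Theorem \ref{thm:nonunique} shows that (3) fails.
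\end{proof}

\begin{rem}
Theorem \ref{thm:main} is false for $n=2$. The equation $u_{xy}=\frac12u_{yy}^2$ is hyperbolic and not MA. If $u$ is a $C^2$ solution, then $q=u_y$ is a $C^1$ solution of $q_x=\frac12q_y^2$. A non-characteristic curve is transverse to both $\partial_x-q_y\partial_y$ and $\partial_y$. So Cauchy data on it determine $q$, by Haar's uniqueness theorem for $C^1$ solutions of first order equations \cite{Haar}, and then determine $u$.
\end{rem}

\subsection{The sign of the quartic}

For $n=2$, the sign of the product of the two MA invariants divides generic hyperbolic PDE into two classes \cite{The}. For $n\geq3$, the corresponding distinction decides whether a solution can be changed on a small compact set.

\begin{thm}\label{thm:sign}
Let $\bar u$ be a smooth solution near $x_0$, and let $z=j^2\bar u(x_0)$. Let $B_a$ be the open ball of radius $a$ about $x_0$.
\begin{enumerate}
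\item Suppose that $I_z$ takes both signs on null covectors. Then for small $a$, every $\phi\in C_c^\infty(B_a)$ with $|D^2\phi|\leq a$ is a $C^1$ limit of functions $w\in C^{2,\alpha}_c(B_a)$ satisfying $F[\bar u+w]=0$.
\item Suppose that $I_z$ vanishes on no null covector. Then for small $a$, the only $w\in C_c^2(B_a)$ with $|D^2w|\leq a$ and $F[\bar u+w]=0$ is $w=0$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Put $v=\bar u+\phi$ and $r=-F[v]\in C_c^\infty(B_a)$, so that $|r|=O(a)$. For small $a$, Theorem \ref{thm:flex} applies to both $(F,r)$ and $(-F,-r)$. It gives functions $w^+$ and $w^-$, as small as we like in $C^1$, such that $w^\pm$ vanishes to second order on $\{\pm r\leq0\}$. On $\{\pm r\geq0\}$ we therefore have
\[
F[v+w^++w^-]=F[v+w^\pm]=F[v]+r=0.
\]
Take $w=\phi+w^++w^-$.

(2) The projectivized null cone is connected, so we may assume that $I_z>0$ on it. By compactness there are $c,C>0$ with
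\begin{equation}\label{coercive}
I_z(\xi)+Cg_z(\xi,\xi)^2\geq c|\xi|^4\qquad\text{for all }\xi.
\end{equation}
Let $L$ be the linearization of the equation at $\bar u$. Its adjoint is hyperbolic, so $L^*f=0$ has a smooth local solution with $f(x_0)=1$. Write $\|\cdot\|$ for the $L^2$ norm. Poincar\'e's inequality gives $\|w\|+\|Dw\|=O(a)\|D^2w\|$.

Expand $\int fF[\bar u+w]\,dx=0$ to second order in $w$. The linear term vanishes, which leaves
\[
\int H_z(D^2w,D^2w)\,dx=O(a)\|D^2w\|^2.
\]
The equation itself gives $\|g_z\cdot D^2w\|=O(a)\|D^2w\|$. By \eqref{coercive} and Plancherel's theorem, $c\|D^2w\|^2\leq O(a)\|D^2w\|^2$. Hence $w=0$ for small $a$.
\end{proof}

\subsection{Examples}

\begin{example}
The dispersionless KP equation $u_{xt}=\frac12u_{xx}^2+u_{yy}$ is hyperbolic, and $I=\xi_x^4$ up to sign. Theorem \ref{thm:nonunique} applies at every point of every smooth solution, and across every non-characteristic surface.
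\end{example}

\begin{example}
Consider the nonlinear wave system
\begin{equation}\label{nws}
\varrho_t+\operatorname{div}\mathbf m=0,\qquad\mathbf m_t+\nabla P(\varrho)=0
\end{equation}
in $d\geq2$ space dimensions, with $P'(\varrho_0)>0$ and $P''(\varrho_0)\neq0$. If $u_{tt}=P(\Delta u)$, then $(\varrho,\mathbf m)=(\Delta u,-\nabla u_t)$ is a weak solution of \eqref{nws}. Up to sign, the quartic of this scalar equation is $P''|\xi'|^4$, where $\xi'$ is the spatial part of $\xi$.

Apply Theorem \ref{thm:nonunique} to $\bar u=\varrho_0|x|^2/(2d)+P(\varrho_0)t^2/2$. Each resulting $u$ is recovered from $\varrho$ by integrating twice in $t$, so distinct germs $u$ give distinct germs $\varrho$. Thus, for $\alpha<\alpha_{d+1}$, the system \eqref{nws} has uncountably many local $C^\alpha$ weak solutions equal to $(\varrho_0,0)$ for $t\leq0$. They have no shocks, and $\mathbf m$ is curl-free. We do not claim that they satisfy an entropy inequality.
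\end{example}

\section{Conclusions}

In three or more variables, uniqueness of classical solutions with smooth Cauchy data is decided fibre by fibre. It holds exactly when each fibre of the PDE is locally a hyperplane section of $LG(n,2n)$. We close with three questions.
\begin{enumerate}
\item For a non-MA equation, what is the infimum of the exponents $\alpha$ for which uniqueness holds in $C^{2,\alpha}$? It lies in $[\alpha_n,1]$. Does it depend on $n$?
\item For an MA equation with $n\geq3$, are two $C^2$ solutions with the same Cauchy data equal when the data are not smooth?
\item Which alternative of Theorem \ref{thm:sign} holds, if either, when $I_z$ has zeros on the null cone but does not change sign?
\end{enumerate}

\appendix

\section{The eikonal equation}

\begin{lem}\label{lem:eikonal}
Let $g_0$ be a nondegenerate symmetric form and $\xi_*$ a null covector. There are a neighbourhood of $(g_0,\xi_*)$ and a constant $L$ with the following property. Let $(g_1,\xi)$ lie in this neighbourhood, with $g_1(\xi,\xi)=0$. Let $g(y)$ be smooth on $\{|y|_\infty\leq L\}$, with $|D^l(g-g_1)|\leq C_l\tau$ for all $l\geq0$. If $\tau$ is small, there is a smooth function $\Phi$ on $\{|y|_\infty\leq1\}$ with
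\[
g(d\Phi,d\Phi)=0,\qquad|D^l(d\Phi-\xi)|\leq C_l'\tau\quad(l\geq0).
\]
The required smallness of $\tau$ and the constants $C_l'$ depend only on $g_0$, $\xi_*$ and the sequence $(C_l)$.
\end{lem}

\begin{proof}
Some component of $g_0\xi_*$ is nonzero. After permuting coordinates, let it be the zeroth. Near $(g_0,\xi_*)$, the equation $g(\zeta,\zeta)=0$ then reads $\zeta_0=h(g,\zeta')$, with $h$ smooth. Shrink the neighbourhood so that $|\partial_{\zeta'}h|\leq V_0$ on it, and put $L=2V_0+3$.

We solve $\partial_0\Phi=h(g(y),\partial'\Phi)$, with $\Phi(0,y')=\xi'\cdot y'$, by characteristics:
\[
\frac{dy'}{dy^0}=-\partial_{\zeta'}h(g(y),\zeta'),\qquad\frac{d\zeta'}{dy^0}=\partial_{y'}\big[h(g(y),\zeta')\big],\qquad(y',\zeta')|_{y^0=0}=(s,\xi').
\]
Here $|y^0|\leq1$ and $|s|_\infty\leq V_0+2$. For $g\equiv g_1$ the solution is $y'=s+y^0V$, $\zeta'=\xi'$, where $V=-\partial_{\zeta'}h(g_1,\xi')$. The vector field for $g$ differs from the one for $g_1$ by $O(\tau)$ in every $C^l$ norm. By Gronwall's inequality, the same holds for the solutions as functions of $(y^0,s)$.

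For small $\tau$, the map $(y^0,s)\mapsto(y^0,y')$ is therefore a diffeomorphism onto a set containing the unit cube, and its inverse has bounded derivatives of each order. The method of characteristics gives a solution $\Phi$ with $d\Phi=(h(g(y),\zeta'),\zeta')$. The estimates follow, since $\xi=(h(g_1,\xi'),\xi')$.
\end{proof}

\begin{thebibliography}{HMR86}

\bibitem[Boi91]{Boillat} G. Boillat. Sur l'\'equation g\'en\'erale de Monge--Amp\`ere \`a plusieurs variables. \emph{C. R. Acad. Sci. Paris S\'er. I}, 313:805--808, 1991.

\bibitem[Bon70]{Bonami} A. Bonami. \'Etude des coefficients de Fourier des fonctions de $L^p(G)$. \emph{Ann. Inst. Fourier}, 20:335--402, 1970.

\bibitem[CDS12]{CDS} S. Conti, C. De Lellis and L. Sz\'ekelyhidi Jr. $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings. In \emph{Nonlinear Partial Differential Equations}, Abel Symp. 7, 83--116. Springer, 2012.

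\bibitem[CFK26]{CFK} J. Cheng, C. Faile and S. G. Krupa. The unique limit of the Glimm--Lax construction for Sobolev data and obstructions to 1-d convex integration. arXiv:2601.01349.

\bibitem[CJS87]{CJS} F. Colombini, E. Jannelli and S. Spagnolo. Non-uniqueness in hyperbolic Cauchy problems. \emph{Ann. of Math.}, 126:495--524, 1987.

\bibitem[CM08]{CM} F. Colombini and G. M\'etivier. The Cauchy problem for wave equations with non Lipschitz coefficients; application to continuation of solutions of some nonlinear wave equations. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 41:177--220, 2008.

\bibitem[CVY24]{CVY} R. M. Chen, A. F. Vasseur and C. Yu. Non-uniqueness for continuous solutions to 1D hyperbolic systems. arXiv:2407.02927.

\bibitem[DS13]{DS} C. De Lellis and L. Sz\'ekelyhidi Jr. Dissipative continuous Euler flows. \emph{Invent. Math.}, 193:377--407, 2013.

\bibitem[EL75]{EL} P. Erd\H{o}s and L. Lov\'asz. Problems and results on 3-chromatic hypergraphs and some related questions. In \emph{Infinite and Finite Sets}, 609--627. North-Holland, 1975.

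\bibitem[FKN21]{FKN} E. V. Ferapontov, B. Kruglikov and V. Novikov. Integrability of dispersionless Hirota type equations and the symplectic Monge--Amp\`ere property. \emph{Int. Math. Res. Not.}, 2021. arXiv:1707.08070.

\bibitem[GK22]{GK} V. Giri and H. Kwon. On non-uniqueness of continuous entropy solutions to the isentropic compressible Euler equations. \emph{Arch. Ration. Mech. Anal.}, 245:1213--1283, 2022.

\bibitem[Haa28]{Haar} A. Haar. Sur l'unicit\'e des solutions des \'equations aux d\'eriv\'ees partielles. \emph{C. R. Acad. Sci. Paris}, 187:23--25, 1928.

\bibitem[HMR86]{HMR} J. K. Hunter, A. Majda and R. Rosales. Resonantly interacting, weakly nonlinear hyperbolic waves II. Several space variables. \emph{Stud. Appl. Math.}, 75:187--226, 1986.

\bibitem[HW52]{HW} P. Hartman and A. Wintner. On hyperbolic partial differential equations. \emph{Amer. J. Math.}, 74:834--864, 1952.

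\bibitem[Ise17]{Isett} P. Isett. \emph{H\"older Continuous Euler Flows in Three Dimensions with Compact Support in Time}. Ann. of Math. Stud. 196. Princeton University Press, 2017.

\bibitem[Lew28]{Lewy} H. Lewy. \"Uber das Anfangswertproblem einer hyperbolischen nichtlinearen partiellen Differentialgleichung zweiter Ordnung mit zwei unabh\"angigen Ver\"anderlichen. \emph{Math. Ann.}, 98:179--191, 1928.

\bibitem[MQ25]{MQ1} S. Mao and P. Qu. Non-uniqueness for the nonlinear dynamical Lam\'e system. arXiv:2502.07385.

\bibitem[MQ26]{MQ2} S. Mao and P. Qu. An Onsager-type theorem for the compressible Euler equations. arXiv:2610.41499.

\bibitem[Nas54]{Nash} J. Nash. $C^1$ isometric imbeddings. \emph{Ann. of Math.}, 60:383--396, 1954.

\bibitem[SZ54]{SZ} R. Salem and A. Zygmund. Some properties of trigonometric series whose terms have random signs. \emph{Acta Math.}, 91:245--301, 1954.

\bibitem[Tay11]{Taylor} M. E. Taylor. \emph{Partial Differential Equations III: Nonlinear Equations}. Springer, second edition, 2011.

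\bibitem[The10]{The} D. The. Conformal geometry of surfaces in the Lagrangian--Grassmannian and second order PDE. arXiv:1009.1364.

\end{thebibliography}

\end{document}
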